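\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\U}{\mathsf U}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\begin{center}
{\LARGE The Boltzmann Equation for Polyatomic Molecules:\\[4pt]
Long-Time Derivation from Hamiltonian Dynamics}
\end{center}
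\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract:} {\small Kinetic models of polyatomic gases start from a postulated collision law, while rigorous derivations of the Boltzmann equation from mechanics concern particles without internal structure. We derive the polyatomic Boltzmann equation in the Boltzmann--Grad limit on the three-dimensional torus. The molecules have a general Hamiltonian internal dynamics and interact through any smooth, bounded pair potential of finite range. All correlation functions converge in $L^1$ on every time interval on which the limit equation has a solution that is bounded by a Maxwellian and uniformly continuous in space. The collision operator is given by two-body scattering, averaged over the free internal motion. If that motion is ergodic on energy surfaces, the limit is the Boltzmann equation with a continuous internal energy variable. The proof needs no symmetry, regularity or nondegeneracy of the scattering map.}

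\textbf{Keywords:} {\small Boltzmann equation, Polyatomic gases, Boltzmann--Grad limit, Propagation of chaos, Cluster expansion}

\textbf{MSC Classification:} {\small 82C40, 35Q20, 35Q70, 76P05, 82C22}

\section{Introduction}

A polyatomic molecule stores energy in rotation and vibration, and collisions exchange this energy with that of translation. The mathematical theory usually describes this by a continuous internal energy $I$, a weight $I^{\delta/2-1}$, and a microreversible transition probability \cite{BDLP}. In this formulation Bernhoff \cite{Be} proved that the linearized collision operator is a compact perturbation of the collision frequency. The Cauchy problem is studied in \cite{GP,DL}, and general spaces of internal states in \cite{BBG}. In all this work the collision law is postulated. There are classical formal derivations from mechanics \cite{Cu,HD,LP}. Here we prove that an equation of this kind describes a mechanical gas.

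For particles without structure, the derivation for short times is due to Lanford \cite{La} for hard spheres, and to \cite{Ki,GST,PSS} for radial potentials of finite range. Deng, Hani and Ma \cite{DHM1,DHM2} removed the restriction on time for hard spheres, in the whole space and on the torus. Long-time results for monatomic short-range potentials appear in the recent preprints \cite{OAI,DJW}. As far as we know, no rigorous derivation has been given for molecules that exchange internal and translational energy, even for short times.

Two difficulties are new. First, the internal state moves on the time scale of a collision, so its phase has to be averaged. Second, almost nothing is known about the scattering map. It has no formula, it may be chaotic, and molecules may stay bound for long times. In \cite{DHM1,DHM2,OAI} recollisions are shown to be rare by varying the parameters of collisions, using the hard-sphere law or the rotational symmetry of a central force. Neither is available here.

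We prove convergence on the whole interval of existence of a regular solution. The overall strategy is that of Deng, Hani and Ma. Time is cut into layers, the kinetic solution is subtracted at each cut, and the correlation errors \cite{PS} are followed back to time zero with logarithmic cutoffs. On one layer we use the cluster expansion on trajectories of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. The small parameter $T/\sqrt L$ for $L$ layers, a second and finer time mesh, and the reduction to a positive density of extra contacts also appear in \cite{OAI}.

The treatment of recollisions is different. Its main tool is Galilean invariance. If two groups of molecules have to meet at two separated times, then both their relative position and their relative velocity are constrained, whatever happens inside each group. An argument on short cycles in graphs produces enough such double meetings. Two further ingredients are a norm that measures observables under rigid translations of groups of molecules, and a lemma on gaps in the expansion, which allows us to truncate it without any bound on the number of recollisions.

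Section \ref{S2} describes the mechanical system and the limit equation, and Section \ref{S3} states the results. The proof occupies the remaining sections: the expansion on one layer in Section \ref{S4}, recollisions in Section \ref{S5}, averaging in Section \ref{S6}, and the iteration over layers in Section \ref{S7}.

\section{Kinetic model}\label{S2}

\subsection{Molecular dynamics}

The internal state of a molecule is a point $y$ of a symplectic manifold $Y$ with Liouville measure $dy$. The internal energy is a smooth proper function $I:Y\to[0,\infty)$, and we assume that the volume of $\{I\le R\}$ grows at most polynomially in $R$. Let $\varphi_t$ be the Hamiltonian flow of $I$. A function is called \emph{invariant} if it is unchanged by $y\mapsto\varphi_ty$. Examples are the linear rotor $Y=T^*\mathbb S^2$, the rigid body $Y=T^*SO(3)$, harmonic or anharmonic oscillators, and coupled systems of these.

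With $\T^3=\R^3/\mathbb Z^3$, the state of a molecule and its energy are
\[
z=(x,\xi,y)\in\Omega=\T^3\times\R^3\times Y,\qquad E(z)=\tfrac12|\xi|^2+I(y).
\]
For several molecules, $E$ denotes the sum of their energies. The pair potential is a smooth bounded function $\Phi$ on $\R^3\times Y\times Y$ with
\begin{equation}\label{Phi}
\Phi(q,y,y_*)=\Phi(-q,y_*,y),\qquad \Phi(q,y,y_*)=0\quad\text{for }|q|\ge\tfrac12 .
\end{equation}
The value $\frac12$ is a normalization. We take the Hamiltonian $E+\sum_{i<j}\Phi(q_i-q_j,y_i,y_j)$ and multiply lengths and times by a small $\eps>0$. The equations of motion become
\begin{equation}\label{newton}
\dot x_i=\xi_i,\qquad \dot\xi_i=-\nabla_{x_i}\cV,\qquad \dot y_i=\eps^{-1}\mathsf X_i\big(I(y_i)+\cV\big),
\end{equation}
where $\mathsf X_i$ takes the Hamiltonian vector field in $y_i$ and
\[
\cV=\sum_{i<j}\Phi_{ij},\qquad \Phi_{ij}=\Phi\big((x_i-x_j)/\eps,y_i,y_j\big).
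\]
The flow is global and preserves volume and $E+\cV$.

Put $\mu=\eps^{-2}$. The initial configuration $Z(0)$ is a Poisson point process on $\Omega$ with intensity $\mu f_0$, and $Z(t)$ is its evolution. The correlation functions $F^\eps_k$ are defined by
\[
\int_{\Omega^k}\psi\,F_k^\eps(t)=\mu^{-k}\,\Ex\sum_{i_1,\dots,i_k\ \text{distinct}}\psi\big(z_{i_1}(t),\dots,z_{i_k}(t)\big).
\]

\subsection{Collision operator}

Consider two molecules in $\R^3$ with $\eps=1$ and relative position $q$. They enter and leave the ball $|q|<1$ through
\[
\Sigma_\mp=\{(\omega,\xi,\xi_*,y,y_*):\ \omega\in\mathbb S^2,\ \mp(\xi-\xi_*)\cdot\omega>0\}.
\]
These sets carry the flux measure $d\nu=|(\xi-\xi_*)\cdot\omega|\,d\omega\,d\xi\,d\xi_*\,dy\,dy_*$. Follow a point of $\Sigma_+$ backward in time, and let $D$ be the time it spends in the ball. The resulting pieces of orbits are disjoint, and those with $E\le R$ fill the volume $\int_{E\le R}D\,d\nu$ inside a compact set. Hence $D<\infty$ almost everywhere. The same holds forward from $\Sigma_-$, and orbits tangent to the sphere are straight lines. Up to null sets, we therefore obtain a bijection
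\begin{equation}\label{scatt}
\Sigma_+\to\Sigma_-,\qquad(\omega,\xi,\xi_*,y,y_*)\mapsto(\omega',\xi',\xi_*',y',y_*').
\end{equation}
It conserves momentum and $E$. It also preserves $\nu$, as does any map between transversal sections of a volume-preserving flow. With the usual abbreviations, put
\[
Q^0(f,g)(z)=\int_{\mathbb S^2\times\R^3\times Y}(f'g_*'-fg_*)\,\big((\xi-\xi_*)\cdot\omega\big)_+\,d\omega\,d\xi_*\,dy_* .
\]

Let $\Pi$ be the conditional expectation onto invariant functions. The invariant sets $\{I\le R\}$ have finite volume, so the mean ergodic theorem gives
\begin{equation}\label{erg}
\frac1S\int_0^Sg(x,\xi,\varphi_{-s}y)\,ds\to\Pi g\quad\text{in }L^1(\Omega)\text{ as }S\to\infty,
\end{equation}
uniformly on compact subsets of $L^1(\Omega)$. The polyatomic Boltzmann equation is
\begin{equation}\label{BE}
\partial_tf+\xi\cdot\nabla_xf=Q(f,f),\qquad Q=\Pi Q^0 .
\end{equation}
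Let $b>0$. By the properties of \eqref{scatt}, both $Q^0$ and $Q$ satisfy
\begin{equation}\label{Qb}
\begin{aligned}
|Q(f,g)|&\le C_b(1+|\xi|)e^{-bE}&&\text{if }|f|,|g|\le e^{-bE},\\
\|Q(f,g)\|_{L^1}+\|Q(g,f)\|_{L^1}&\le C_b\|(1+|\xi|)f\|_{L^1}&&\text{if }|g|\le e^{-bE}.
\end{aligned}
\end{equation}

\subsection{Maxwellian distributions and regular solutions}

\begin{definition}
A \emph{regular solution} on $[0,T]$ is an invariant Borel function $f$ that solves \eqref{BE} in Duhamel form, is uniformly continuous in $x$ uniformly in $(t,\xi,y)$, and satisfies, for some $C_0,\beta>0$,
\begin{equation}\label{gauss}
|f(t,z)|\le C_0e^{-5\beta E(z)}.
\end{equation}
\end{definition}

Every Maxwellian $c\exp(-b(\frac12|\xi-u|^2+I))$ is a stationary regular solution. The next statement therefore gives nonstationary regular solutions that last for any prescribed number of mean free times.

\begin{proposition}\label{Pex}
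Let $\bar f$ be a regular solution on $[0,T]$ with $|\bar f|\le C_0e^{-bE}$. There is $\eta>0$ such that every invariant $f_0$ that is uniformly continuous in $x$ and satisfies $|f_0-\bar f(0)|\le\eta e^{-bE}$ is the initial value of a regular solution on $[0,T]$.
\end{proposition}

\begin{proof}
Put $b(t)=b(1-t/2T)$ and measure $f-\bar f$ in the norm $\sup e^{-Kt+b(t)E}|f-\bar f|$, with $K\ge1$. By \eqref{Qb}, on the ball of radius $e^{-KT}$ the Duhamel map has Lipschitz constant at most
\[
C\sup_z\frac{1+|\xi|}{K+bE/2T}\le CK^{-1/2}.
\]
For large $K$ and $\eta=\frac12e^{-KT}$ it is a contraction of this ball. It preserves invariance and uniform continuity in $x$, and both properties pass to the limit.
\end{proof}

\section{Main results}\label{S3}

Let $Y$, $I$ and $\Phi$ be as in Section \ref{S2}.

\begin{theorem}\label{T1}
Let $T<\infty$, and let $f$ be a regular solution of \eqref{BE} on $[0,T]$ with $f(0)=f_0\ge0$. Then for every $k\ge1$,
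\[
\lim_{\eps\to0}\ \sup_{0\le t\le T}\big\|F_k^\eps(t)-f(t)^{\otimes k}\big\|_{L^1(\Omega^k)}=0 .
\]
\end{theorem}

The theorem is proved in Sections \ref{S4}--\ref{S7}.

\begin{corollary}
For every bounded Borel function $\psi$, the random variable $\mu^{-1}\sum_i\psi(z_i(t))$ converges to $\int\psi f(t)$ in mean square, uniformly in $t\le T$.
\end{corollary}

\begin{proof}
Expand the square and apply Theorem \ref{T1} with $k=1,2$.
\end{proof}

The continuous internal energy model arises when $I$ is the only invariant of the internal motion.

\begin{corollary}\label{C2}
Assume in addition that every invariant function on $Y$ is almost everywhere a function of $I$, and that the image of $dy$ under $I$ is $cI^{\delta/2-1}dI$. Then the distribution of $(x,\xi,I)$ converges in $L^1$ to $F=cI^{\delta/2-1}f$, and $\partial_tF+\xi\cdot\nabla_xF=\widehat Q(F,F)$, where
\begin{equation}\label{weak}
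\int\widehat Q(F,F)\,\psi\,d\xi\,dI=\int\left(\frac{F'F_*'}{(I'I_*')^{\delta/2-1}}-\frac{FF_*}{(II_*)^{\delta/2-1}}\right)\psi\,dA .
\end{equation}
The measure $dA$ is carried by the collisions that conserve momentum and energy, and is unchanged by exchanging the two molecules. Suppose also that $Y$ has an antisymplectic involution $\iota$ with $I\circ\iota=I$ and $\Phi(-q,\iota y,\iota y_*)=\Phi(q,y,y_*)$. Then $dA$ is microreversible, that is, unchanged by exchanging primed and unprimed variables.
\end{corollary}

\begin{proof}
Let $dA$ be the image of $c^{-2}\nu$ under the map from $\Sigma_+$ to the velocities and internal energies on the two sides of \eqref{scatt}. Since $\Pi$ does not change integrals against invariant functions, \eqref{weak} is the weak form of $Q$. The exchange symmetry follows from \eqref{Phi}. The map $(q,\xi,\xi_*,y,y_*)\mapsto(-q,\xi,\xi_*,\iota y,\iota y_*)$ reverses the two-body flow and preserves $\nu$, the velocities and the internal energies. Its composition with \eqref{scatt} is thus a $\nu$-preserving map of $\Sigma_+$ that exchanges the primed and unprimed values of $(\xi,\xi_*,I,I_*)$.
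\end{proof}

\begin{remark}
Formula \eqref{weak} is the weak form on which \cite[Section 2.2]{Be} is based. Here the weight and the transition measure are determined by the Hamiltonian. The assumptions on $(Y,I)$ hold with $\delta=2$ for one harmonic oscillator. They hold with any integer $\delta\ge2$ for the geodesic flow on a compact connected manifold of negative curvature and dimension $\delta$ \cite{An}. For a linear rotor, $f$ is instead a function of $x$, $\xi$ and the angular momentum, as in \cite[\S\S1--3]{LP}.
\end{remark}

\begin{remark}
The potential need not be repulsive, radial or thermodynamically stable. It must be bounded, so hard cores are not covered. The theorem gives no rate of convergence. We do not claim that $dA$ has a cross section satisfying the bounds in \cite{Be}, or that the model kernels listed there come from a potential.
\end{remark}

\section{Expansion on one time layer}\label{S4}

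From now on $f$ is as in Theorem \ref{T1}. For a large integer $L\ge T$ put
\[
\tau_0=T/L,\qquad\kappa=L^{-1/2},\qquad a=\beta/L,\qquad\lambda=\lceil|\log\eps|\rceil .
\]
A \emph{layer} is a closed time interval of length $\tau\le\tau_0$. Constants $C$ depend only on the model, $T$, $\beta$ and $C_0$, and \emph{not on $L$}. Constants $C_L$ may also depend on $L$. We fix $L$ so large that $C\kappa^{1/2}\le\frac18$ for finitely many constants $C$ met below, and then let $\eps\to0$. All estimates are uniform in the lengths of the layers.

Until Section \ref{S73} we replace $\cV$ in \eqref{newton} by
\begin{equation}\label{sat}
\tfrac12\sum_i\chi\Big(\sum_{j\ne i}\Phi_{ij}\Big),
\end{equation}
where $\chi$ is smooth and bounded, with $\chi(u)=u$ for $|u|\le10\|\Phi\|_\infty+1$. Two molecules are in \emph{contact} when their distance is at most $\eps$. Sections \ref{S4} and \ref{S5} use only $\dot x_i=\xi_i$ and the following properties of this dynamics.
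\begin{itemize}
\item[(D1)] It preserves volume and commutes with the Galilean transformations $(x_i,\xi_i)\mapsto(x_i+X+tW,\xi_i+W)$.
\item[(D2)] For $n$ molecules, the values of $E$ at any two times differ by at most $Cn$.
\item[(D3)] Two groups of molecules move in the same way together as separately, up to their first mutual contact, in either direction of time. A single molecule has constant velocity and energy.
\end{itemize}

\subsection{Clusters and diagrams}

Fix a layer and prescribe the states of the molecules at a time $s_0$ in it. A \emph{body} is a nonempty finite set of molecules. Let $B$ be a finite set of disjoint bodies. For $S\subset B$, let the molecules of $S$ evolve without the others, and join two bodies if they have a contact during the layer. Write $\cl_S(i)$ for the component of the body $i$, and call $S$ \emph{connected} if there is only one component.

Let $\pi$ be a partition of $B$ into connected sets, called \emph{clusters}, and let $\pi(i)$ be the cluster of $i$. We let each cluster evolve separately. A contact within a cluster is \emph{real}, and a contact between different clusters is an \emph{overlap}. Let $\Gamma$ be a graph on the clusters whose edges are overlapping pairs, and let $|\Gamma|$ be its number of edges. The unions of clusters given by the components of $\Gamma$ are the \emph{parts} of $(\pi,\Gamma)$.

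\begin{lemma}\label{Lmob}
For $H\subset B$ and any vector-valued function $\Psi$,
\[
\sum_{H\subset S\subset B}(-1)^{|B\setminus S|}\Psi\big((\cl_S(i))_{i\in H}\big)=\sum_{(\pi,\Gamma)}(-1)^{|\Gamma|}\Psi\big((\pi(i))_{i\in H}\big),
\]
where the last sum is over the pairs on $B$ all of whose parts meet $H$.
\end{lemma}

\begin{proof}
By (D3), a partition of $S$ into connected sets is the partition into components exactly when it has no overlaps. The indicator of this is $\sum_\Gamma(-1)^{|\Gamma|}$. So $\Psi((\cl_S(i))_i)$ is the sum of $(-1)^{|\Gamma|}\Psi((\pi(i))_i)$ over all pairs on $S$. Let $B'$ be the union of the parts that meet $H$. The sum of $(-1)^{|\Gamma|}$ over all pairs on $S\setminus B'$ is $1$. Hence $\Psi((\cl_S(i))_i)$ is the sum, over $H\subset B'\subset S$, of the right-hand side of the lemma for $B'$. M\"obius inversion concludes.
\end{proof}

A \emph{diagram} is a pair $(\pi,\Gamma)$ in which $\Gamma$ is a forest. Penrose's inequality \cite{Pe} states that the sum of $(-1)^{|\Gamma|}$ over the connected spanning subgraphs of a finite graph is bounded in absolute value by the number of its spanning trees. The sum in Lemma \ref{Lmob} is therefore bounded by the sum of $|\Psi|$ over diagrams. This remains true under any restriction on the parts.

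Order the times of the layer by going first from $s_0$ to one end, and then from $s_0$ to the other end. Run through the real contacts in this order, breaking ties by a fixed order of the pairs. Keep a contact if it joins two bodies not yet connected by those kept before. Add the first contact for each edge of $\Gamma$. The contacts $(i,i',s)$ so selected, between molecules $i,i'$ at time $s$, are the \emph{links} of the diagram. With $k$ bodies and $j$ parts there are $k-j$ links, and they form a forest.

\begin{lemma}\label{Lforest}
Translate the $k$ bodies at time $s_0$ by $X\in(\T^3)^k$, and let $\Theta\ge0$ be a function of $X$ and the diagram. Let $w(i,i',s)\ge0$ be weights that depend on $X$ and the diagram only through the pairs and times of the real contacts preceding $s$. Suppose that $\Theta=0$ unless
\[
\sum_{i<i'}\Big(\eps\,w(i,i',s_0)+\int w(i,i',s)\,|\xi_i(s)-\xi_{i'}(s)|\,ds\Big)\le A .
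\]
Then
\[
\int\sum_{\text{diagrams with $j$ parts}}\Theta\prod_{\text{links}}w\ dX\le\frac{(C\eps^2A)^{k-j}}{(k-j)!}\,\sup\int_{(\T^3)^j}\Theta\,dX',
\]
where $X'$ translates the parts and the supremum is over $X$ and the diagram.
\end{lemma}

\begin{proof}
Add the links one at a time, first the real ones in order and then the overlaps. Each link joins two groups of bodies, and we take their relative translation as an integration variable. Together with $X'$, these variables parametrize $X$ with unit Jacobian. The linked pairs determine the diagram, and neither the diagram nor the weights change with $X'$. If two trajectories are known up to translation, the relative translations for which their first contact falls in $ds$ have measure at most
\begin{equation}\label{tube}
C\eps^2\big(\eps\,\delta_{s_0}(ds)+|\xi_i(s)-\xi_{i'}(s)|\,ds\big),
\end{equation}
where $\delta_{s_0}$ is the Dirac mass.

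Let there be $p_0$ real links at time $s_0$, $p_1$ other real links, and $p_2$ overlaps. The links of the first kind form an unordered set of pairs and contribute at most $(C\eps^2A)^{p_0}/p_0!$.

Suppose the real links up to a given one have been added. Before the next one there is no real contact between different groups. By (D3), the velocities and weights up to its time are those of the present groups evolving separately, so they are already determined. Let $\alpha(s)$ be the integral of $\sum_{i<i'}w|\xi_i-\xi_{i'}|$ over the times preceding $s$. By \eqref{tube}, $\alpha$ maps the weighted measure of the next link to at most $C\eps^2$ times Lebesgue measure. The values of $\alpha$ at successive links are nondecreasing, and at most $A$ when $\Theta\ne0$. So these links contribute at most $(C\eps^2A)^{p_1}/p_1!$.

The motion of every cluster is now known up to translation. The overlaps form an unordered set of pairs and contribute at most $(C\eps^2A)^{p_2}/p_2!$. Sum over $p_0+p_1+p_2=k-j$.
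\end{proof}

Suppose there are at most $n$ molecules, with energy at most $E$ at time $s_0$, and put $V^2=1+E/n$. By (D2), $\sum|\xi_i|^2\le CnV^2$ throughout the layer. For $w=1$ we can thus take $A=Cn^2V(\tau+\eps)$. For $p\le n$ we have $n^{2p}\le e^{2n}p!^2$ and $V^p\le a^{-p/2}e^{anV^2}$. Since $\tau_0a^{-1/2}=C\kappa$, it follows that
\begin{equation}\label{cost}
\frac{(C\eps^2A)^p}{p!}\le C^ne^{aE}\,p!\,\Big(\frac\kappa\mu\Big)^p\Big(\frac{\tau+\eps}{\tau_0}\Big)^p .
\end{equation}

\subsection{Observables and norms}

An \emph{observable of order $\rho$} is a bounded symmetric Borel function $G$ on $\Omega^\rho$. For a finite configuration $Z$ put $\U G(Z)=\sum_{H\subset Z,\,|H|=\rho}G(H)$. For $n$ molecules $B$ given at the beginning of a layer, put
\begin{equation}\label{Dn}
\cD_nG(B)=\sum_{H\subset B,\ |H|=\rho}\ \sum_{H\subset S\subset B}(-1)^{|B\setminus S|}G(z_H^S),
\end{equation}
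where $z_H^S$ is the state of $H$ at the end of the layer when only $S$ is present. The molecules of $H$ are called \emph{roots}. By M\"obius inversion,
\begin{equation}\label{exact}
\U G\big(Z(t+\tau)\big)=\sum_{n\ge\rho}\U\cD_nG\big(Z(t)\big).
\end{equation}
For a function $g$ on $\Omega$ and $m\le\rho$, define the observable of order $\rho-m$
\[
\cC^g_mG(z)=\frac{\mu^m}{m!}\int_{\Omega^m}G(z,z')\,g^{\otimes m}(z')\,dz' .
\]
The binomial formula gives
\begin{equation}\label{binom}
\sum_{m_1+m_2=m}\cC^{g_1}_{m_1}\cC^{g_2}_{m_2}=\cC_m^{g_1+g_2}.
\end{equation}
For a Poisson process with intensity $\mu g$ one has $\Ex\,\U G=\cC^g_\rho G$.

We use two norms,
\[
\|G\|_b=\sup\ e^{-bE(z)}\,\frac{(\mu/\kappa)^k}{k!}\int_{(\T^3)^k}|G(z+X)|\,dX,\qquad
|G|_b=\frac{(\mu/\kappa)^\rho}{\rho!}\int|G|e^{-bE}dz .
\]
The supremum is over $z\in\Omega^\rho$ and over all partitions of the $\rho$ molecules into any number $k$ of bodies, which $X$ translates rigidly. For $\rho=0$ both norms are the absolute value. The partition into single molecules gives $|G|_{3\beta}\le C^\rho\|G\|_\beta$. We also write
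\[
[g]=\int\operatorname*{ess\,sup}_x|g|\ e^{\beta E}\,d\xi\,dy .
\]

\begin{lemma}\label{Lnorm}
For $0\le b\le\beta$ and $3\beta\le b'\le4\beta$,
\begin{align*}
\|\cC_m^gG\|_b&\le2^\rho(\kappa[g])^m\|G\|_b,&
|\cC^g_mG|_{b'}&\le2^\rho\big(\kappa\|ge^{4\beta E}\|_\infty\big)^m|G|_{b'},\\
\|\cD_nG\|_{b+a}&\le C^n\|G\|_b,&
|\cD_nG|_{b'+a}&\le C^n\big((\tau+\eps)/\tau_0\big)^{n-\rho}|G|_{b'} .
\end{align*}
\end{lemma}

\begin{proof}
The bounds on $\cC^g_m$ follow from the definitions. For the first, each integrated molecule is treated as one more body.

For the third bound, fix a partition $B_1,\dots,B_k$ of $B$ and a set $H$ in \eqref{Dn}. The sum over $S$ is a sum over the sets $S_i=S\cap B_i$. If $B_i$ does not meet $H$, use the identity
\[
\sum_{S_i\subset B_i}(-1)^{|B_i\setminus S_i|}F(S_i)=\sum_{\emptyset\ne S_i\subset B_i}(-1)^{|B_i\setminus S_i|}\big(F(S_i)-F(\emptyset)\big).
\]
This writes the sum over $S$ as at most $2^n$ signed sums of the kind in Lemma \ref{Lmob}, with the $k$ bodies $S_i$. In each diagram every part contains a root, so $j$ parts divide $H$ into $j$ bodies. By (D1) and (D2), the integral of $|G|$ over the translations of the parts is at most
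\[
C^ne^{bE}j!\,(\kappa/\mu)^j\|G\|_b .
\]
Apply Lemma \ref{Lforest} and \eqref{cost}, use $j!\,(k-j)!\le k!$, and sum over $j$ and $H$.

For the fourth bound, fix $H$ and apply Lemma \ref{Lmob} with $H$ as one body and each other molecule as a body. Each diagram has a single part. For each $\pi$, change variables to the states at the end of the layer. This preserves volume and changes $e^{-(b'+a)E}$ by a factor at most $C^n$. Lemma \ref{Lforest}, with $s_0$ at the end of the layer, and \eqref{cost} with $p=n-\rho$ now bound the integral over the positions of $B\setminus H$. The remaining variables of $B\setminus H$ give a factor $C^n$. Finally use $\rho!\,(n-\rho)!\le n!$.
\end{proof}

\subsection{Cancellation of independent parts}

Let $|g|\le C_0e^{-5\beta E}$. For $b+a\le\beta$, Lemma \ref{Lnorm} and the choice of $L$ give
\begin{equation}\label{geom}
\|\cC^g_{n-\rho'}\cD_nG\|_{b+a}\le C^n\kappa^{n-\rho'}\|G\|_b\le C^{\rho'}4^{-n}\|G\|_b .
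\end{equation}
The same holds for the norms $|\cdot|_{b'}$ when $3\beta\le b'\le4\beta-a$. We may therefore define an observable $\cE_{\rho'}G$ of order $\rho'$, and a function $g^\tau$ on $\Omega$, by
\[
\cE_{\rho'}G=\sum_n\cC^g_{n-\rho'}\cD_nG,\qquad \mu\int\psi\,g^\tau=\cE_0\psi\quad\text{for all $\psi$ of order }1 .
\]
Since $|\cE_0\psi|\le C\kappa|\psi|_{3\beta}$, we have
\begin{equation}\label{gtau}
|g^\tau|\le Ce^{-3\beta E}.
\end{equation}
If $g\ge0$, then by \eqref{exact} $g^\tau$ is the first correlation function at time $\tau$ for Poisson data with intensity $\mu g$.

Insert Lemma \ref{Lmob}, with single molecules as bodies, into $\cC^g_{n-\rho'}\cD_nG$. Call the $\rho'$ molecules that are not integrated \emph{old}. Call a part \emph{lone} if it contains exactly one root and no old molecule. Let $\cB_{n,\rho'}G$ be the sum of the terms without lone parts.

\begin{lemma}\label{Lcancel}
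If $\|G\|_\beta<\infty$, then $|\cB_{n,\rho'}G|_{3\beta}\le C^{\rho'}4^{-n}\|G\|_\beta$ and
\[
\cE_{\rho'}G=\sum_{m,n}\cB_{n,\rho'}\,\cC_m^{g^\tau}G .
\]
\end{lemma}

\begin{proof}
By Penrose's inequality, $|\cB_{n,\rho'}G|_{3\beta}\le C^n\kappa^{n-\rho'}\mathcal I$, where
\begin{equation}\label{Iint}
\mathcal I=\frac{(\mu/\kappa)^n}{n!}\sum_H\int_{\Omega^n}\sum_{\text{diagrams}}|G(z_H^\pi)|\,e^{-3\beta E}dz .
\end{equation}
Here $z^\pi_H$ is the final state of the roots, every part contains a root, and no part is lone. Lemma \ref{Lforest} and \eqref{cost} give $\mathcal I\le C^n\|G\|_\beta$, as in the previous proof. This bound holds even if lone parts are allowed, so the series for $\cE_{\rho'}G$ may be rearranged.

There are no constraints between different parts. By the definition of $g^\tau$, summing and integrating over one lone part amounts to integrating its root against $\mu g^\tau$. An unordered family of $m$ lone parts therefore gives $\cC_m^{g^\tau}$.
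\end{proof}

\section{Bounds on recollisions}\label{S5}

The aim of this section is Proposition \ref{Pkey}. It says that $\cB_{n,\rho'}G$ is smaller than any exponential when $\rho'$ is substantially smaller than $\rho$.

\subsection{A volume estimate}

A \emph{scheme} on $P$ molecules assigns a partition of the molecules to each of at most $L$ consecutive layers. During a layer, the sets of its partition evolve separately. The resulting motion satisfies (D1) and (D3), and (D2) with a constant $C_L$. Its \emph{contact graph} joins all pairs that are in contact at some time, whether they interact or not. If there are no layers, this refers to a single instant.

\begin{lemma}\label{Lvol}
Fix a scheme on $P$ molecules and a time in its interval, which we call $0$. Let $V\ge1$, $2\eps\le h\le1$ and $0\le u\le P$. Consider the states at time $0$ with the following properties.
\begin{itemize}
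\item[(i)] Each molecule has energy at most $V^2/2$ at all times.
\item[(ii)] The contact graph has $c$ components.
\item[(iii)] There is a forest $\fM$ of pairs, each of which has a contact at a time $s\le-h$ and moves on straight lines during $[s,0]$. When $\fM$ is added edge by edge to the graph of contacts at times $\ge0$, at least $u$ edges close a cycle.
\end{itemize}
These states have volume at most
\[
(CPV/h)^{CP}\mu^{c-P-d},\qquad d=\frac{u^2}{CP\log2P}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: merging the molecules into blocks.} Run through the contacts at times $\ge0$ chronologically and keep those that close no cycle. This gives an ordered forest $\fF$. Let $\Delta\ge0$ be an integer, to be chosen in Step 2. Start with single molecules as blocks, and treat the edges of $\fF$ in order. For the current edge, let $k\le\infty$ be the distance between the blocks of its endpoints, in the graph whose vertices are the current blocks and whose edges are those of $\fM$.
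\begin{itemize}
\item If $k=0$, do nothing.
\item If $k>\Delta$, merge the two blocks, using the current edge.
\item If $1\le k\le\Delta$, take a shortest path $A_0,\dots,A_k$ of blocks. Merge $A_0,\dots,A_{k-1}$ one at a time, using the edges of the path. Then merge the result with $A_k$, using both the last edge of the path and the current edge of $\fF$. We call this last merger \emph{double}.
\end{itemize}
Afterwards, run backward through the contacts at negative times, and merge two blocks whenever they have a contact. The final blocks are the components of the contact graph, so there are $P-c$ mergers. Let $d'$ of them be double.

\emph{Step 2: there are many double mergers.} If $u=0$, take $\Delta=0$. Otherwise put $\theta=u/2P$, let $r$ be the least integer with $(1+\theta)^r>P$, and put $\Delta=2r+1$. Thus $\Delta\le C(P/u)\log2P$.

Let $\fM_0$ consist of the edges of $\fM$ used while $\fF$ is treated, so that $|\fM_0|\le\Delta d'$. Let $\fF_0$ consist of the edges of $\fF$ for which $k\le\Delta$. The treatment of $\fF$ makes $|\fF|-|\fF_0|+|\fM_0|$ mergers. It makes at least $|\fF|$, because each tree of $\fF$ ends up inside one block. Hence $|\fF_0|\le\Delta d'$.

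Every cycle of the multigraph $\fF\cup\fM$ contains an edge of $\fF$. If the cycle has length at most $\Delta$, its last edge in the order of $\fF$ belongs to $\fF_0$, because the earlier ones already lie inside blocks. So the multigraph $(\fF\setminus\fF_0)\cup\fM$ has no cycle of length at most $2r+1$. By (iii) it has at least $u-\Delta d'$ independent cycles.

We claim that it has at most $\theta P$ independent cycles. Let $B_i$ be the ball of radius $i$ around a vertex. For some $i<r$ we have $|B_{i+1}|\le(1+\theta)|B_i|$. Since $B_{i+1}$ spans a tree, at most $\theta|B_i|$ edges leave $B_i$. Delete them and repeat outside $B_i$. After at most $\theta P$ deletions a forest remains, which proves the claim. It follows that $d'\ge u/2\Delta\ge d$.

\emph{Step 3: integration.} Round the time of each contact used towards $0$, to a multiple of $\eps/V$. At the rounded time the two molecules are within distance $3\eps$. Record the sequence of mergers, with the pairs and rounded times used. For a given $d'$ there are at most
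\[
(CP)^{CP}(CV/\eps)^{P-c+d'}
\]
records. We bound the volume belonging to one record.

Let the molecule with the least label be the leader of its block. Attach to each merger the differences $X\in\T^3$ and $W\in\R^3$ of the positions and velocities of the two leaders at time $0$. Then $|W|\le2V$. These variables, the positions and velocities of the $c$ final leaders, and all the $y_i$ are coordinates with unit Jacobian.

Consider a contact used in a merger, with rounded time $s$. Suppose first that it is an edge of $\fF$ or comes from the backward run. Then neither of the two blocks has touched a molecule outside itself between time $0$ and this contact. By (D3), the two positions at time $s$ can be computed by letting each block evolve alone. For an edge of $\fM$ the positions are $x_i+s\xi_i$ and $x_{i'}+s\xi_{i'}$. In both cases (D1) shows that the constraint has the form
\begin{equation}\label{constr}
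\operatorname{dist}(X+sW+\zeta,\mathbb Z^3)\le3\eps,
\end{equation}
where $\zeta$ depends only on the $y_i$ and on the variables of earlier mergers.

One constraint \eqref{constr} leaves a set of $(X,W)$ of measure at most $C\eps^3V^3$. A double merger has two constraints, at times with $s-s'\ge h/2$. They confine $(s-s')W$ to a ball of radius $6\eps$ modulo $\mathbb Z^3$. This leaves a set of $W$ of measure at most $C\eps^3(V+1/h)^3$, and for each $W$ a set of $X$ of measure at most $C\eps^3$.

Integrate the mergers in reverse order, and then the remaining variables, using (i) and the polynomial growth of the volume of $\{I\le R\}$. The record has volume at most $(CV/h)^{CP}\eps^{3(P-c+d')}$. Multiply by the number of records and sum over $d\le d'\le P$.
\end{proof}

\subsection{Admissible observables}

Each observable below is attached to a time followed by a given list of at most $L$ \emph{future layers}. The observable $\cD_nG$ has one more future layer than $G$. For $z\in\Omega^\rho$ and $p\ge\rho$ put
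\[
\cN_p(z)=\sum_{p'=\rho}^p\ \sum_{\text{schemes}}\ \int_{\Omega^{p'-\rho}}\mu^{p'-\rho-c(z,z')}e^{-\beta E(z')}\,dz' .
\]
The inner sum is over the schemes on $p'$ molecules for the future layers, and $c(z,z')$ is the number of components of the contact graph. The function $\cN_p$ increases with $p$, and $\cN_p\le(Cp)^{C_Lp}\mu^p$. If $|G|\le\cN_p$ and $|g|\le Ce^{-\beta E}$, then
\begin{equation}\label{Nprop}
|\cC^g_mG|\le C^m\cN_p,\qquad|\cD_nG|\le(2n)^n\cN_{p+n}.
\end{equation}
The first bound is immediate. For the second, bound $\cD_nG$ by the sum over $H$ and diagrams. There are at most $2^n$ sets $H$, and at most $n^n$ forests for each $\pi$. Extend each scheme by the new layer as follows. In that layer $B$ moves according to $\pi$ and the molecules $z'$ move freely. In the later layers the molecules of $B\setminus H$ move freely. Every molecule of $B$ is connected to a root, so the number of components does not increase. This proves \eqref{Nprop}.

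\begin{definition}
Let $p,M\ge1$. An observable $G$ of order $\rho$ with $l$ future layers is \emph{$(p,M)$-admissible} if
\[
\rho\le p\le\lambda^M,\qquad\|G\|_{la}\le1,\qquad|G|\le\lambda^{Mp}\cN_p .
\]
\end{definition}

\begin{proposition}\label{Pkey}
Given $M\ge1$ and $\eta>0$, the following holds for all small $\eps$. Let $G$ be $(p,M)$-admissible of order $\rho$, with fewer than $L$ future layers. If $n\le p$ and $\rho-\rho'\ge p/M$, then
\[
|\cB_{n,\rho'}G|_{3\beta}\le\eta^p .
\]
\end{proposition}

\begin{proof}
Since $\eta$ is arbitrary, it suffices to prove this bound for $\mathcal I$ in \eqref{Iint}. We may assume $n\ge\rho$, so $n\ge p/M$. Put $\gamma=1/(8M)$. At most $\rho'$ parts have exactly one root. The number $j$ of parts therefore satisfies
\begin{equation}\label{excess}
\rho-j\ge\tfrac12(\rho-\rho')\ge4\gamma p .
\end{equation}

Let $s\in[0,\tau]$ measure time backward from the end of the layer. Take small numbers $\theta,\sigma>0$ and cut $[0,\tau]$ into at most $2/\sigma$ \emph{slices} $[m\sigma,(m+1)\sigma)$. Let $k_m$ be the number of molecules with a real contact in slice $m$. At a time $s$ in slice $m$, call a molecule \emph{busy} if $s<m\sigma+\theta\sigma$, or if it has a real contact in $[m\sigma,s)$. The number $n_*(s)$ of busy molecules satisfies
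\begin{equation}\label{busy}
\int_0^\tau n_*(s)\,ds\le2\theta n+\sigma\sum_mk_m .
\end{equation}
Define the links from $s_0=0$, and \emph{mark} a link if one of its molecules is busy at its time. We divide the diagrams into three classes. For each $\pi$ we may use the states at any time of the layer as integration variables, at the cost of a factor $C^n$.

\emph{(a) Diagrams with $\sigma\sum k_m>3\theta n$.} More than $\theta/\sigma$ slices then have $k_m\ge\theta n$. So the indicator of this class is at most $(\sigma/\theta)\sum_m\mathbf 1_{k_m\ge\theta n}$. For a given $m$, apply Lemma \ref{Lforest} with a different order of time, which starts at $s_0=m\sigma$ and passes through slice $m$ first. In this order at least $k_m/2$ links lie in the slice. Take $w=1/\sigma$ in the slice and $w=1$ elsewhere. For $\eps\le\sigma$ we can take $A=Cn^2V$, which costs a factor $C_L^n$ in \eqref{cost}. This class contributes at most
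\[
(2/\theta)\,C_L^n\,\sigma^{\theta n/2}.
\]

\emph{(b) Other diagrams with at least $\gamma p$ marked links.} Take $s_0=0$. Let $w=\theta^{-1/2}$ if one of the two molecules is busy, and $w=1$ otherwise. By the Cauchy--Schwarz inequality, the sum of $|\xi_i-\xi_{i'}|$ over pairs with a busy molecule is at most $Cn^2V(n_*/n)^{1/2}$. By \eqref{busy}, the time integral of $(n_*/n)^{1/2}$ is at most $(5\theta)^{1/2}$. For $\eps^2\le\theta$ we can again take $A=Cn^2V$. This class contributes at most $C_L^n\theta^{\gamma p/2}$.

We now fix first $\theta$ and then $\sigma$ so that each of these two classes contributes at most $\eta^p/3$. Below, $C'$ may depend on $L$, $M$, $\theta$ and $\sigma$.

\emph{(c) The remaining diagrams.} These have fewer than $\gamma p$ marked links. Insert $|G|\le\lambda^{Mp}\cN_p$, and fix $H$, $\pi$, $p'$ and the scheme in $\cN_p$. As in the proof of \eqref{Nprop}, we obtain a scheme on $P=n+p'-\rho\le2p$ molecules. Up to a factor $\lambda^{C'p}$, which accounts for all these choices and for $\Gamma$, we must bound
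\begin{equation}\label{hard}
\int\mu^{P-c}e^{-\beta E}\,dz .
\end{equation}
The integral is over the states at the beginning of the layer for which some $\Gamma$ gives a diagram of class (c). The number $c$ counts the components formed by the $p'$ molecules in the future layers. Let $c_0\le c$ be the number of components of the whole contact graph, and fix the values of $c$ and $c_0$.

The region $E>\lambda^{M+2}$ contributes at most $(C\mu)^P\exp(-\beta\lambda^{M+2}/2)\le\mu^{-p}$. Outside it, condition (i) of Lemma \ref{Lvol} holds with $V=\lambda^{M+2}$. If $c-c_0\ge\gamma p$, that lemma with $u=0$ bounds the rest of \eqref{hard} by $\lambda^{C'p}\mu^{-\gamma p}$.

Suppose $c-c_0<\gamma p$. The future contacts among the $p'$ molecules divide all $P$ molecules into $c+n-\rho$ components. Add the $n-j$ links slice by slice, in order of increasing $m$, taking the unmarked links first in each slice. At least $c_0$ components remain. By \eqref{excess}, the number of links that close a cycle is at least
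\[
(n-j)-(c+n-\rho-c_0)\ge3\gamma p .
\]
At least $2\gamma p$ of these are unmarked, and at least $\gamma\sigma p$ of the latter lie in one slice $m$. The two molecules of an unmarked link in this slice move on straight lines between the link and the backward time $m\sigma$. These two times differ by at least $\theta\sigma$. So Lemma \ref{Lvol} applies at the backward time $m\sigma$, with $\fM$ the set of unmarked links in the slice, $h=\theta\sigma$ and $u=\gamma\sigma p$. It gives $d\ge p/(C'\log\lambda)$.

Summing over $m$, $c$ and $c_0$, we find that class (c) contributes at most
\[
\lambda^{C'p}\big(\mu^{-\gamma p}+\mu^{-p/(C'\log\lambda)}\big).
\]
Since $\log\mu\ge\lambda$, this is at most $\eta^p/3$ for small $\eps$.
\end{proof}

\section{Averaging of the internal motion}\label{S6}

We now identify the limit on a single layer, starting from Poisson data.

\begin{proposition}\label{Pone}
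Let $g=f(t_0)$. As $\eps\to0$, we have $[g^\tau-f(t_0+\tau)]\to0$, uniformly for $\tau\le\tau_0$ and $0\le t_0\le T-\tau$.
\end{proposition}

\begin{proof}
We may assume $g\ge0$. Indeed, the conclusion then shows that $f(t_0+\tau)\ge0$, and so $f\ge0$ by induction. Let $Z(t)$ start from Poisson data with intensity $\mu g$. By \eqref{exact} and \eqref{geom}, for $t\le\tau_0$,
\begin{equation}\label{short}
\Ex\,\U G(Z(t))=\cE_0G,\qquad|\cE_0G|\le C|G|_{3\beta+a}.
\end{equation}
Fix a small $h>0$ and let $\eps\le h$. Let $\cT_h$ denote transport of densities by the free flow, including the internal motion. Let $\cT^{(2)}_h$ denote transport by the flow of two interacting molecules. Put
\[
J(g_1,g_2)(z)=\mu\int\big(\cT_h^{(2)}(g_1\otimes g_2)-\cT_hg_1\otimes\cT_hg_2\big)(z,z_*)\,dz_* .
\]
Only pairs that have a contact contribute. Hence \eqref{tube} gives
\begin{equation}\label{Jlip}
\|J(g_1,g_2)\|_{L^1}+\|J(g_2,g_1)\|_{L^1}\le Ch\|(1+|\xi|)g_1\|_{L^1}\quad\text{if }|g_2|\le e^{-3\beta E}.
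\end{equation}
All errors below are measured in $L^1(\Omega)$ and are uniform in $t_0$ and $t$. We write $o_\eps(1)$ for an error that tends to zero with $\eps$ when $h$ is fixed.

\emph{Step 1: the particle system.} For $t+h\le\tau$ we claim that
\begin{equation}\label{step1}
g^{t+h}=\cT_hg^t+J(g^t,g^t)+O(h^2)+o_\eps(1).
\end{equation}
Let $|\psi|\le1$, and let $G_n=\cD_n(\psi/\mu)$ for a layer of length $h$. Then $\int\psi g^{t+h}=\sum_n\Ex\,\U G_n(Z(t))$. The term $n=1$ is $\int\psi\,\cT_hg^t$. Lemma \ref{Lnorm} gives $|G_n|_{3\beta+a}\le C_L^nh^{n-1}$, so by \eqref{short} the terms $n\ge3$ sum to $O(h^2)$.

For $n=2$ apply Lemma \ref{Lcancel} to $\cE_0G_2$. The term $m=2$ is $\cC_2^{g^t}G_2=\int\psi J(g^t,g^t)$. The terms with $m=1$ vanish, because their only part would be lone. The terms with $m=0$ are $\cB_{n,0}G_2$, $n\ge2$, and are bounded by $C_L4^{-n}$. By Lemma \ref{Lnorm} and \eqref{Nprop}, $G_2/C_L$ is admissible with $p$ and $M$ independent of $\eps$. So each of these terms tends to zero by Proposition \ref{Pkey}, uniformly in $\psi$. This proves \eqref{step1}.

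\emph{Step 2: the kinetic solution.} We claim that
\begin{equation}\label{step2}
f(t+h)=\cT_hf(t)+J(f(t),f(t))+o(h)+o_\eps(1).
\end{equation}
By \eqref{Qb} and \eqref{gauss}, $f(t)$ and $Q^0(f,f)(t)$ are continuous in $t$ with values in $L^1$. On invariant functions $\cT_h$ is ordinary transport in $x$. Hence $f(t+h)=\cT_hf(t)+hQ(f,f)(t)+o(h)$, and it remains to compare $J(f,f)$ with $hQ(f,f)$.

In $J(f,f)$, the pairs $(z,z_*)$ that are in contact contribute $O(\eps)$, and those with $E>1/h$ contribute $o(h)$. The remaining pairs move by at most $C\sqrt h$, so periodicity plays no role. Such a pair contributes only if it left contact a time $s\in(0,h)$ earlier. This means that
\[
x-x_*=\eps\omega+s(\xi-\xi_*),\qquad\mu\,dx_*=\big((\xi-\xi_*)\cdot\omega\big)_+\,d\omega\,ds .
\]
At that moment the first molecule had the internal state $\varphi_{-s/\eps}y$. We replace $y_*$ by its value at that moment, which preserves $dy_*$. This defines a point of $\Sigma_+$, and the collision ending there lasted a time $\eps D$.

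The cases with $s+\eps D\ge h$ contribute at most $C\int\min(h,\eps D)e^{-5\beta E}d\nu=o_\eps(1)$. In the other cases, at the beginning of the step the molecules had the velocities $\xi',\xi'_*$, internal states on the free orbits of $y',y_*'$, and positions within $C\sqrt h$ of $x$. Since $f$ is invariant, uniformly continuous in $x$ and bounded by \eqref{gauss}, we obtain
\[
J(f,f)(z)=\int_0^hQ^0(f,f)(x,\xi,\varphi_{-s/\eps}y)\,ds+o(h)+o_\eps(1).
\]
By \eqref{erg} the integral equals $hQ(f,f)+o_\eps(1)$. This proves \eqref{step2}.

\emph{Step 3: comparison.} Put $r(t)=g^t-f(t_0+t)$. Subtract \eqref{step2} from \eqref{step1}, and use \eqref{Jlip} and \eqref{gtau}, splitting velocities at $|\xi|=R\ge1$. This gives
\[
\|r(t+h)\|_{L^1}\le(1+CRh)\|r(t)\|_{L^1}+Che^{-\beta R^2}+o(h)+o_\eps(1).
\]
A final step shorter than $h$ adds $O(h)$, and $r(0)=0$. Iterate, and let $\eps\to0$, then $h\to0$, then $R\to\infty$. Since $e^{CR-\beta R^2}\to0$, we find $\|r(\tau)\|_{L^1}\to0$ uniformly.

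The map $g\mapsto g^\tau$ commutes with translations. By Lemma \ref{Lnorm}, it is a geometrically convergent series of multilinear maps from $e^{-4\beta E}L^\infty$ to $e^{-3\beta E}L^\infty$. By \eqref{gauss} and uniform continuity, translations of $f$ are continuous in $e^{-4\beta E}L^\infty$, uniformly in time. So $re^{3\beta E}$ has a modulus of continuity $\varpi$ in $x$ that is independent of $\eps$, $t_0$ and $\tau$. Averaging over balls of radius $u$ gives
\[
[r]\le C\varpi(u)+Cu^{-3}\|re^{\beta E}\|_{L^1}\le C\varpi(u)+Cu^{-3}\|r\|_{L^1}^{1/2}.
\]
Let $\eps\to0$ and then $u\to0$.
\end{proof}

\section{Propagation of chaos}\label{S7}

\subsection{Gaps in the expansion}

Proposition \ref{Pkey} covers only logarithmically many molecules, so the expansion \eqref{exact} has to be truncated. Fix a layer and take single molecules as bodies. Let $\mathbf e_A$ be the unit vectors in the space $\ell^1$ indexed by sets $A$ of molecules. For $|B|=n$ put
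\[
v_i(B)=\sum_{i\in S\subset B}(-1)^{|B\setminus S|}\,\mathbf e_{\cl_S(i)},\qquad W_n(B)=\sum_{i\in B}\|v_i(B)\|_{\ell^1}.
\]
The observable $W_n$ takes integer values. It is at least $1$ if $B$ is connected, because $\mathbf e_B$ then has coefficient $1$ in $v_i(B)$. It satisfies
\begin{equation}\label{Wb}
\|W_n/\mu\|_a\le C^n/\kappa,\qquad W_n/\mu\le n2^n\cN_n .
\end{equation}
The first bound is proved like the third bound of Lemma \ref{Lnorm}, with one root, $j=1$, and $|G|$ replaced by $\|\mathbf e_A\|_{\ell^1}/\mu=1/\mu$. For the second, Lemma \ref{Lmob} shows that $W_n(B)=0$ unless some partition of $B$ gives a connected contact graph.

\begin{lemma}\label{Lgap}
Let $Z$ be a finite configuration and $\Lambda\ge2$. Suppose that $\U W_n(Z)=0$ for $\Lambda\le n\le2\Lambda^2$. Then $\cD_nG$ vanishes on the subsets of $Z$, for every $G$ of order $\rho$ and every $n>\rho\Lambda$.
\end{lemma}

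\begin{proof}
First, every connected subset of $Z$ has fewer than $\Lambda$ elements. Otherwise, consider the first time at which the contacts in such a subset create a component of size at least $\Lambda$. Join the earlier components one at a time, along the contacts at that instant, until the size reaches $\Lambda$. By (D3) the resulting set is connected. Its size is less than $2\Lambda$, which contradicts the hypothesis.

Next, $v_i(B)=0$ whenever $B\subset Z$ and $|B|\ge\Lambda$. Let $B$ be a minimal counterexample. Then $|B|>2\Lambda^2$, so besides $A_0=\cl_B(i)$ it has components $A_1,\dots,A_m$ with $m\ge\Lambda$. For $K\subset\{1,\dots,m\}$ put $S_K=A_0\cup\bigcup_{k\in K}A_k$. The component of $i$ in $S_K$ is still $A_0$, so
\[
\mathbf e_{A_0}=\sum_{i\in B'\subset S_K}v_i(B').
\]
Take the alternating sum over $K$. It shows that the vectors $v_i(B')$, over those $B'\subset B$ that contain $i$ and meet every $A_k$, sum to zero. All these sets have at least $\Lambda$ elements, so by minimality only $B'=B$ can contribute. Thus $v_i(B)=0$, a contradiction.

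Consequently each indicator $\mathbf 1_{\cl_S(i)=A}$ is a polynomial of degree at most $\Lambda-2$ in the variables $\mathbf 1_{j\in S}$, $j\in Z\setminus\{i\}$. For fixed $H$, the function $S\mapsto G(z_H^S)$ is a linear combination of products of $\rho$ such indicators. The inner sum in \eqref{Dn} is one of its coefficients of degree $n-\rho$, and so it vanishes for $n>\rho\Lambda$.
\end{proof}

\subsection{Iteration over the layers}

Fix $t\le T$, and put $\tau=t/L$, $t_l=l\tau$ and $f_l=f(t_l)$. An observable \emph{at level $l$} is attached to the time $t_l$ and has the $L-l$ future layers that fill $[t_l,t]$. Define the centred sum
\[
\U_lG=\sum_m\U\cC_m^{-f_l}G\,\big(Z(t_l)\big).
\]
By \eqref{binom},
\begin{equation}\label{centre}
\U G\big(Z(t_l)\big)=\sum_m\U_l\,\cC_m^{f_l}G,\qquad\Ex\,\U_0G=0\quad\text{if }\rho\ge1 .
\end{equation}

\begin{proposition}\label{Pmain}
Given $M\ge1$ and $0<\eta\le\frac14$, the following holds for all small $\eps$, uniformly in $t$. If $G$ is $(p,M)$-admissible of order $\rho$ at a level $l\le L$, then
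\begin{equation}\label{main}
|\Ex\,\U_lG|\le e^{-\lambda^2p}+\sum_{R\ge\rho}2^{R+L}\alpha_R,
\end{equation}
where $\alpha_R\le C^R|G|_{3\beta}$ for all $R$, and $\alpha_R\le\eta^R$ for $R\ge p/M$.
\end{proposition}

\begin{proof}
We use induction on $l$, for all $M$ and $\eta$ at once. The case $l=0$ follows from \eqref{centre}. Below, $M'$ denotes constants that do not depend on $\eps$, $t$, $p$ or $G$.

\emph{Step 1: uncentred sums.} We first show that the proposition at level $l$ implies
\begin{equation}\label{unc}
|\Ex\,\U G(Z(t_l))|\le2^L(C\kappa^{1/2})^\rho\qquad\text{if }\rho\ge p/2 .
\end{equation}
We may assume $M\ge4$. Use \eqref{centre} and apply \eqref{main}, with $\eta=\kappa^2$, to the admissible observables $C^{-\rho}\cC^{f_l}_mG$. The terms with $R\ge p/4$ contribute at most $2^LC^\rho\eta^{\rho/4}$, and the terms $e^{-\lambda^2p}$ are smaller still. Terms with $R<p/4$ occur only if $m>\rho/2$, and then $|\cC_m^{f_l}G|_{3\beta}\le C^\rho\kappa^{\rho/2}$. This proves \eqref{unc}.

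\emph{Step 2: truncation.} Assume the proposition at level $l-1$. Let $G$ be $(p,M)$-admissible at level $l$, and let $\max(p,\lambda^3)\le\Lambda\le\lambda^{M'}$. We claim that
\begin{equation}\label{trunc}
\Ex\Big|\U G(Z(t_l))-\sum_{n\le\Lambda}\U\cD_nG(Z(t_{l-1}))\Big|\le2^{-\Lambda}.
\end{equation}
Put $\Lambda'=\lambda^2\Lambda$ and let $\Lambda<n\le2\Lambda'^2$. By Lemma \ref{Lnorm}, \eqref{Nprop} and \eqref{Wb}, the observables $C^{-n}|\cD_nG|$ and $C^{-n}\kappa W_n/\mu$ are $(2n,M')$-admissible at level $l-1$, and they have order $n$. So \eqref{unc} and the choice of $L$ give, at time $t_{l-1}$,
\[
\Ex\,\U|\cD_nG|\le C_L8^{-n},\qquad\Ex\,\U W_n\le C_L\mu\,8^{-n}.
\]
Thus $Z(t_{l-1})$ satisfies the hypothesis of Lemma \ref{Lgap} with $\Lambda'$, except on an event of probability at most $4^{-\Lambda'}$.

Outside this event, \eqref{exact} bounds the difference in \eqref{trunc} by $\sum_{\Lambda<n\le\rho\Lambda'}\U|\cD_nG|$, whose expectation is at most $C_L8^{-\Lambda}$. On the event we use $\|G\|_\infty\le\mu^{2p}$ and $|\cD_nG|\le3^n\|G\|_\infty$. These bound the difference by $C\mu^{2p}(1+|Z|)^\Lambda$. The number $|Z|$ of molecules is a Poisson variable with mean at most $C\mu$, so this bound has $L^2$ norm at most $(C\mu)^{3\Lambda}$. The event therefore contributes at most $(C\mu)^{3\Lambda}2^{-\lambda^2\Lambda}$. This proves \eqref{trunc}.

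\emph{Step 3: expansion down to time zero.} Assume the proposition at all levels below $l$. For an observable $F$ of order $\rho$ at level $j$, put
\[
\cA_j^{\rho',\Lambda}F=\sum_m\sum_{n\le\Lambda}\cC^{f_{j-1}}_{n-\rho'}\,\cD_n\,\cC_m^{-f_j}F .
\]
By Lemma \ref{Lnorm} and \eqref{geom}, this operator has norm at most $C^{\rho+\rho'}$ in both families of norms, with the exponent increased by $a$. It differs from $\cA_j^{\rho',\infty}$ by at most $C^{\rho+\rho'}4^{-\Lambda}$. By \eqref{centre}, $\Ex\,\U_jF$ equals $\sum_{\rho'\le\Lambda}\Ex\,\U_{j-1}\cA_j^{\rho',\Lambda}F$, up to the truncation errors \eqref{trunc} for the observables $\cC_m^{-f_j}F$.

Start from $G$ and apply this for $j=l,\dots,1$, with the cutoffs $\Lambda_j=\lambda^3\Lambda_{j+1}$, where $\Lambda_{l+1}=p$. At level $j$ there are at most $(2\Lambda_{j+1})^L$ observables to truncate. By \eqref{Nprop}, each is $(2\Lambda_{j+1},M')$-admissible after division by $C_L^{\Lambda_{j+1}}$. By \eqref{trunc}, the total error is at most $\sum_jC_L^{\Lambda_{j+1}}2^{-\Lambda_j}\le e^{-\lambda^2p}$.

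At level $0$ only observables of order $0$ contribute. What remains is the sum of the numbers
\begin{equation}\label{term}
\cA_1^{\rho_0,\Lambda_1}\cA_2^{\rho_1,\Lambda_2}\cdots\cA_l^{\rho_{l-1},\Lambda_l}G,\qquad\rho_0=0,\quad\rho_j\le\Lambda_{j+1},\quad\rho_l=\rho .
\end{equation}
Put $R=\sum_j\rho_j\ge\rho$. There are at most $2^{R+L}$ terms with a given $R$, and each is at most $C^R|G|_{3\beta}$ in absolute value.

\emph{Step 4: terms with $R\ge p/M$.} We must bound \eqref{term} by $\eta^R$. Since $\rho_0=0$ and $\max_j\rho_j\ge R/L$, there is a layer $j$ with
\[
\rho_j-\rho_{j-1}\ge R/L^2 .
\]
Let $N\ge M$ be a large constant. Since $R\le L^2\Lambda_j/\lambda^3$, we have $NR\le\Lambda_j$ for small $\eps$. In \eqref{term}, replace $\Lambda_j$ by $\infty$, and replace $\Lambda_i$ by $\min(\Lambda_i,NR)$ for $i>j$. This changes the term by at most $LC^R4^{-NR}$.

Let $G'$ be the observable now reached at level $j$. By \eqref{Nprop}, $C^{-R}G'$ is $((L+1)NR,M')$-admissible. Lemma \ref{Lcancel} and \eqref{binom} give
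\[
\cA_j^{\rho_{j-1},\infty}G'=\sum_{m,n}\cB_{n,\rho_{j-1}}\cC^r_mG',\qquad r=(f_{j-1})^\tau-f_j .
\]
Here $|r|\le Ce^{-3\beta E}$, and $[r]\to0$ by Proposition \ref{Pone}. The summand has norm $|\cdot|_{3\beta}$ at most $C^R4^{-n}[r]^m$. So the terms with $n>NR$ contribute at most $C^R4^{-NR}$, and those with $m\ge R/(2L^2)$ contribute at most $C^R[r]^{R/(2L^2)}$.

The other terms have $n\le NR$ and $\rho_j-m-\rho_{j-1}\ge R/(2L^2)$. Proposition \ref{Pkey} applies to $C^{-R}\cC^r_mG'$, and bounds their sum by $\eta_1^R$ for any fixed $\eta_1>0$ and small $\eps$. The operators of the layers below $j$ cost a further factor $C^R$. Altogether, \eqref{term} is bounded by
\[
C^R\big(L\,4^{-NR}+[r]^{R/(2L^2)}+\eta_1^R\big).
\]
Choose $N$ large, $\eta_1$ small, and then $\eps$ small. The bound is then at most $\eta^R$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S73}

Fix $k$, and let $G$ be $(k,k)$-admissible at level $L$. Then $\alpha_R\le\eta^R$ in \eqref{main} for every $R\ge1$, and $\eta$ is arbitrary. Taking also the geometric mean of the two bounds on $\alpha_R$, we obtain, uniformly in $G$ and $t$,
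\begin{equation}\label{final}
\Ex\,\U_LG\to0\quad\text{if }\rho\ge1,\qquad|\Ex\,\U_LG|\le C_L|G|_{3\beta}^{1/2}+e^{-\lambda^2}\quad\text{for all }\rho .
\end{equation}

Let $\psi$ be symmetric on $\Omega^k$ with $|\psi|\le1$, and put $G=\mu^{-k}\psi$. Then $\|G\|_0\le\kappa^{-k}$ and $|G|\le\cN_k$. So all the observables $\cC_m^{f(t)}G$ are $(k,k)$-admissible up to a constant factor. In \eqref{centre}, the term $m=k$ equals $\frac1{k!}\int\psi f(t)^{\otimes k}$, and the expectations of the other terms tend to zero. Since $\Ex\,\U G=\frac1{k!}\int\psi F_k^\eps(t)$, the supremum over $\psi$ gives the theorem for the modified potential \eqref{sat}.

It remains to remove the modification. Let $G$ be $\mu^{-1}$ times the indicator that twelve molecules have a connected contact graph at a given instant. For $k$ bodies its integral over translations is at most $C\mu^{-1}\eps^{3(k-1)}$. Hence
\[
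\|G\|_0\le C_L,\qquad G\le\cN_{12},\qquad|G|_{3\beta}\le C_L\mu^{11}\eps^{33}=C_L\eps^{11}.
\]
By \eqref{centre}, \eqref{final} and Lemma \ref{Lnorm}, the expected number of such groups at any time $t\le T$ is at most $C_L\mu\eps^{11/2}=C_L\eps^{7/2}$. With probability $1-O(\eps^{1/2})$ there is therefore no such group at any time in $\eps^3\mathbb Z\cap[0,T]$.

With probability $1-O(\eps)$, both $|Z|$ and the initial energy $E$ are at most $\eps^{-3}$. By (D2), all speeds are then at most $C\eps^{-3/2}$, and a molecule moves by at most $C\eps^{3/2}$ in time $\eps^3$. On the intersection of these two events, no molecule ever has more than ten others within distance $3\eps/4$. The potential \eqref{sat} then coincides with $\cV$ near the whole trajectory, so the two dynamics agree on $[0,T]$.

By the Cauchy--Schwarz inequality, their $k$th correlation functions differ in $L^1$ by at most
\[
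C_L\,\mu^{-k}\big(\Ex|Z|^{2k}\big)^{1/2}\eps^{1/4},
\]
which tends to zero. This completes the proof. \qed

\end{document}
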